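\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Levenberg--Marquardt iteration for complex polynomial systems\\
\large Equal basins and polynomial complexity from a fixed start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smale proved in 1981 that Newton's method with a small constant step, started at a fixed point, finds a zero of a random complex polynomial in polynomially many iterations with high probability. For $n$ equations, the published bound for his method contains the B\'ezout number $\D$, which is exponential in $n$. We remove this factor by regularizing the Newton step. For every degree pattern, a Levenberg--Marquardt iteration with an explicit damping rule, started at a fixed point, reaches an approximate zero of a Gaussian system of degree at most $d$ in $O(n^{11}d^{19/2}\delta^{-6}\log^7(nd/\delta))$ iterations with probability $1-\delta$. No start system is used. The proof rests on an exact transport law. As the damping is lowered, the Levenberg--Marquardt flow carries the uniform measure on projective space to an explicit measure, and every simple zero attracts exactly the fraction $1/\D$ of the starting points. The law holds for every system. It also gives a smoothed complexity bound, and shows that from a random start the iteration drives the residual of any system to any prescribed tolerance, with high probability, in a number of steps polynomial in $n$, $d$ and the inverse tolerance.
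\end{abstract}

\section{Background}\label{sec:background}

Nonlinear equations are usually solved by iteration. One picks a starting point, linearizes, takes a safeguarded step, and repeats. The local behavior of such methods is well understood. Their global behavior is harder to predict, since the Jacobian may become singular and the residual may have stationary points that are not zeros.

Complex polynomial systems are the standard setting for a global theory, because a solution always exists. Let $f=(f_1,\dots,f_n)$, where $f_i$ is a homogeneous polynomial of degree $d_i\ge1$ in $x=(x_0,\dots,x_n)\in\C^{n+1}$. Write
\[
d=\max_i d_i,\qquad \D=d_1\cdots d_n,\qquad \Delta=\diag(d_1,\dots,d_n),\qquad \|f\|_\infty=\max_{\|x\|=1}\|f(x)\|.
\]
Vectors carry the Euclidean norm and matrices the operator norm. The zeros of $f$ are points of the projective space $\PP^n$, which we represent by unit vectors. A zero $\zeta$ is \emph{simple} if $Df(\zeta)|_{\zeta^\perp}$ is invertible. A generic system has $\D$ zeros, all simple. The unitarily invariant probability measure on $\PP^n$ is denoted by $m$ and called uniform.

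The projective Newton map \cite{Shub93} is
\begin{equation}\label{eq:newton}
x\longmapsto x-\big(Df(x)|_{x^\perp}\big)^{-1}f(x).
\end{equation}
A point is an \emph{approximate zero} associated with $\zeta$ if, for all $k$, its $k$th iterate under \eqref{eq:newton} is closer to $\zeta$ by a factor $2^{1-2^k}$. Distance here is the tangent of the angle \cite{BCSS}. Once an approximate zero is known, further digits are cheap. The difficulty is to reach one.

Random systems are drawn from the usual Gaussian model. A system $g$ is \emph{Gaussian} if the real and imaginary parts of its coefficients in the basis $\binom{d_i}{\alpha}^{1/2}x^\alpha$ are independent standard normal variables. This law is invariant under unitary changes of variables. For a unit vector $x$, the variable $\|g(x)\|^2$ is chi-squared with $2n$ degrees of freedom. We write $N$ for the number of coefficients.

The Levenberg--Marquardt (LM) method \cite{Lev,Mar} adds a Tikhonov penalty to the linearized problem. At a unit vector $x$, its direction is the minimizer of
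\[
\|f(x)+Df(x)w\|^2+\lambda\|w\|^2,\qquad w\in x^\perp .
\]
By Euler's identity, the Jacobian restricted to $x^\perp$ is
\[
J=Df(x)(I-xx^*)=Df(x)-\Delta f(x)x^* .
\]
With $A=JJ^*$, the minimizer is
\begin{equation}\label{eq:v}
v=-(J^*J+\lambda I)^{-1}J^*f(x)=-J^*(A+\lambda I)^{-1}f(x).
\end{equation}
A large damping parameter $\lambda$ gives a short gradient step, and $\lambda=0$ gives the Newton step. Versions of the method differ in how they choose $\lambda$. This paper studies one choice for which the global dynamics can be described exactly.

\section{Introduction}\label{sec:intro}

Smale \cite{Smale81} analyzed the iteration $z\mapsto z-hf(z)/f'(z)$, started at $z=0$, for a random monic polynomial of degree $d$. For a suitable constant step $h$, it enters the region of fast convergence within $O(d^9\delta^{-7})$ iterations, except with probability $\delta$. The algorithm is as simple as one could ask. It starts at a point chosen before the input is seen, and it only evaluates $f$ and $f'$. Does a theorem of this kind hold for $n$ equations, with a bound that is polynomial in $n$ as well as $d$?

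Renegar \cite{Ren} extended the probabilistic analysis to systems, with bounds that are not polynomial in $n$. Armentano and Shub \cite{AS} returned to Smale's algorithm in all dimensions and bounded its average number of steps by $O(d^{3/2}\D n^{3/2}N^{3/2})$. They left open whether the factor $\D$ can be removed. They also pointed to the obstacle: the factor might cancel if the basins of the $\D$ zeros were known to be reasonably balanced. Shub and Smale \cite{SS86} had earlier constructed a generally convergent iteration in several variables, using complex conjugation, without a complexity bound.

The polynomial time solvers developed for Smale's 17th problem \cite{Smale98} take another route. They deform an auxiliary system with a known zero into $f$. Shub and Smale \cite{SS94} proved that good start systems exist. Beltr\'an and Pardo \cite{BP} draw one at random. B\"urgisser and Cucker \cite{BC} give a smoothed analysis of that method and a deterministic algorithm with average cost $N^{O(\log\log N)}$. Lairez extracts a start system from the input itself \cite{Lai17}, and reaches quasi-linear average cost with rigid paths \cite{Lai20}. For real systems with fewer equations than unknowns, Montanari and Subag \cite{MS} use a descent method based on second derivatives. In optimization, the general complexity bounds for the LM method \cite{UY,BDK} count the iterations needed to make the \emph{gradient} of the residual small. They do not guarantee a zero.

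We answer the question affirmatively for a regularized Newton step. The damping rule is
\begin{equation}\label{eq:rule}
\lambda=\theta-r(x),\qquad r(x)=\sum_{i=1}^n d_i|f_i(x)|^2,
\end{equation}
where the level $\theta$ decreases geometrically. We prove three results.
\begin{enumerate}
\item For every system, each simple zero attracts exactly the fraction $1/\D$ of the starting points of the LM flow (Theorem \ref{thm:basins}).
\item For every system with $\|f\|_\infty\le1$, the LM iteration with a constant step and a uniform start reaches $\|f(x)\|^2<\eps$ with probability $1-\delta$. The number of iterations is polynomial in $n$, $d$, $1/\eps$ and $1/\delta$, and the law of the output is known up to an error $\delta$ (Theorem \ref{thm:discrete}).
\item For a Gaussian system of any degree pattern, the iteration reaches an approximate zero from any fixed start in $O(n^{11}d^{19/2}\delta^{-6}\log^7(nd/\delta))$ iterations, with probability $1-\delta$. With a uniform start, a polynomial bound also holds for Gaussian perturbations of an arbitrary system (Theorem \ref{thm:gauss}).
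\end{enumerate}
To our knowledge, the third result is the first bound polynomial in both $n$ and $d$ for a Newton-type iteration that is applied to $f$ alone from a fixed start. It does not settle the question of \cite{AS} for the unregularized path, and its exponents are larger than those of the best homotopy methods.

Two ingredients are classical. The first is Moser's method \cite{Moser} for transporting one symplectic form to another. Divisions of projective space into pieces of equal volume also occur in symplectic packing \cite{MP,Op}. The second is the case $n=1$, where our trajectories are gradient lines of $|f|$. There, equality of the basin areas is the principle behind gravitational allocation, studied by Nazarov, Sodin and Volberg \cite{NSV} in the plane and by Holden, Peres and Zhai \cite{HPZ} on the sphere. What is new is that the rule \eqref{eq:rule} makes the LM flow a Moser flow in every dimension, and that the resulting transport law survives discretization with a polynomially small step. Individual trajectories may be very sensitive to errors, so we compare the laws of the iterates and the flow, not their positions.

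Section \ref{sec:theory} derives the transport law and measures the basins. Section \ref{sec:methods} states the algorithm and its complexity. Section \ref{sec:demo} works out two systems in closed form, and Section \ref{sec:discussion} lists what remains open. The longer proofs are in the appendices. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

\section{Theory}\label{sec:theory}

\subsection{The Flow}

Let $\theta=\theta(t)=e^{-2t}$ for $t\in\mathbb R$, and define $\lambda(x,t)$ by \eqref{eq:rule}. The damping is positive on the sublevel set $U_\theta=\{x\in\PP^n: r(x)<\theta\}$. The \emph{LM flow} is
\begin{equation}\label{eq:ode}
\frac{dx}{dt}=v(x,t),\qquad x\in U_{\theta(t)},
\end{equation}
with $v$ as in \eqref{eq:v}. Since $v\perp x$, and since multiplying $x$ by a phase multiplies $v$ by the same phase, \eqref{eq:ode} is an equation on $\PP^n$.

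The flow can be started at infinite damping. In the variable $s=1/\theta$ it reads
\begin{equation}\label{eq:s}
\frac{dx}{ds}=-\frac12J^*\big(sA+(1-sr)I\big)^{-1}f(x),
\end{equation}
which is smooth at $s=0$. The \emph{start} of a trajectory is its position at $s=0$.

Define
\[
p_x(\lambda)=\det\big(A(x)+\lambda I\big),\qquad \rho(x,t)=\theta^{-n}p_x(\lambda),\qquad \ell(x,t)=\log\frac{\lambda}{\theta}.
\]
Let $\nu_\theta$ be the measure with density $\rho$ with respect to $m$ on $U_\theta$, and with no mass outside $U_\theta$. We will show that $\nu_\theta$ is the law of the flow at level $\theta$.

\subsection{Transport of Volume}

A dot denotes the derivative $\partial_t+v\cdot\nabla$ along the flow, and $\dv$ is the divergence with respect to $m$.

\begin{lemma}[Transport]\label{lem:transport}
Wherever $\lambda>0$,
\begin{equation}\label{eq:transport}
\partial_t\rho+\dv(\rho v)=0,\qquad
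\dot\ell=-2\re\, f^*\Delta(A+\lambda I)^{-1}f ,
\end{equation}
where $f$ stands for $f(x)$. Consequently,
\begin{equation}\label{eq:rate}
\rho\,|\dot\ell|\le 2\sqrt d\;\theta^{1-n}p_x'(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Use the chart $z\mapsto(1,z)$. The squared residual at the corresponding unit vector is
\[
u(z)=\sum_i|f_i(1,z)|^2(1+\|z\|^2)^{-d_i}.
\]
Set
\[
g_k=\partial_{\bar z_k}u,\qquad W_{kj}=\partial_{z_j}\partial_{\bar z_k}u,\qquad
E_{kj}=\partial_{z_j}\partial_{\bar z_k}\log(1+\|z\|^2),\qquad G=E+W/\theta .
\]
The matrices $E$ and $G$ represent $(1,1)$-forms defined on all of $\PP^n$, and $E$ is the Fubini--Study form. Hence the function $\det G/\det E$ and the vector field $-\theta^{-1}G^{-1}g$ do not depend on the choice of unitary coordinates. Any point can be moved to $z=0$. There, with $J$ viewed as an $n\times n$ matrix on $x^\perp$,
\[
E=I,\qquad g=J^*f,\qquad W=J^*J-rI,\qquad G=(J^*J+\lambda I)/\theta .
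\]
It follows that $\rho=\det G/\det E$ and $v=-\theta^{-1}G^{-1}g$ throughout the region $\lambda>0$.

The measure $m$ is a constant times $\det E$ times Lebesgue measure. So the first identity is equivalent to
\[
\partial_t\det G+2\re\sum_j\partial_{z_j}(v_j\det G)=0 .
\]
Since $\partial_tG=2W/\theta$, the first term is the real number $2\theta^{-1}\tr(\adj(G)W)$. The matrix $G$ is a Jacobian matrix with respect to $z$, that is, $\partial_{z_l}G_{kj}=\partial_{z_j}G_{kl}$. Piola's identity for cofactors therefore gives $\sum_j\partial_{z_j}\adj(G)_{jk}=0$. Thus
\[
\sum_j\partial_{z_j}(v_j\det G)=-\theta^{-1}\sum_{j,k}\adj(G)_{jk}\,\partial_{z_j}g_k=-\theta^{-1}\tr(\adj(G)W),
\]
and the two terms cancel.

For the second identity, put $B=(A+\lambda I)^{-1}$. Then $Jv=-f+\lambda Bf$, so
\begin{equation}\label{eq:rdot}
\dot r=2\re\,f^*\Delta Jv=-2r+2\lambda\re\,f^*\Delta Bf .
\end{equation}
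Hence $\dot\lambda=-2\theta-\dot r=-2\lambda(1+\re\,f^*\Delta Bf)$, which gives $\dot\ell$. Finally, $\|\Delta f\|\,\|f\|\le\sqrt d\,r\le\sqrt d\,\theta$ and $\|B\|\le\tr B=p_x'(\lambda)/p_x(\lambda)$. This proves \eqref{eq:rate}.
\end{proof}

The proof explains the rule \eqref{eq:rule}. The complex Hessian of $\|f\|^2$ on $\PP^n$ is $J^*J-rI$, and the LM matrix $J^*J+\lambda I$ is that Hessian plus $\theta I$.

\subsection{Conservation of Mass}

The right side of \eqref{eq:rate} stays bounded as $\lambda\to0$, even where $J$ is singular. This prevents mass from crossing the boundary of $U_\theta$.

\begin{lemma}[Mass]\label{lem:mass}
For every $\theta>0$, the measure $\nu_\theta$ has total mass one. Suppose further that $V$ is open, that $r>\theta$ on $\partial V$, and that the closure of $V$ contains exactly one zero of $f$, which is simple. Then $\nu_\theta(V)=1/\D$.
\end{lemma}

\begin{proof}
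Let $V$ be any open set, and consider an interval of times on which $r>\theta(t)$ on $\partial V$. The choice $V=\PP^n$ is allowed at all times. Take a smooth nondecreasing function $\psi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $a>0$, extend $\psi(\ell+a)$ by zero outside $U_\theta$. The result is smooth and vanishes near $\partial V$. By \eqref{eq:transport} and the divergence theorem,
\[
\frac{d}{dt}\int_V\psi(\ell+a)\rho\,dm=\int_V\psi'(\ell+a)\,\dot\ell\,\rho\,dm .
\]
By \eqref{eq:rate}, the last integrand is bounded on compact time intervals, uniformly in $a$. It vanishes unless $0<\lambda\le e^{1-a}\theta$, so it tends to zero pointwise as $a\to\infty$. By dominated convergence, $\nu_{\theta(t)}(V)$ is constant in $t$.

For $V=\PP^n$, let $\theta\to\infty$. Then $U_\theta=\PP^n$ and $\rho\to1$ uniformly, so the constant is one.

For the second claim, let $\theta\to0$. The set $V\cap U_\theta$ shrinks to the zero $\zeta$. In the chart centered at $\zeta$, substitute $z=\sqrt\theta\,J(\zeta)^{-1}\Delta^{-1/2}y$. In the variable $y$ the set $V\cap U_\theta$ is bounded, and on it
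\[
\frac r\theta\to\|y\|^2,\qquad p_x(\lambda)\to|\det J(\zeta)|^2,\qquad
dm=(1+o(1))\frac{n!}{\pi^n}\,\frac{\theta^n\,dy}{\D\,|\det J(\zeta)|^2}.
\]
The unit ball of $\C^n$ has volume $\pi^n/n!$, so the constant is $1/\D$.
\end{proof}

\subsection{Size of the Basins}

\begin{theorem}[Equal basins]\label{thm:basins}
Let $f$ be any system. For almost every start, the solution of \eqref{eq:ode} exists for all $t$ and satisfies $\|f(x(t))\|<e^{-t}$. If the start is uniform, then $x(t)$ has law $\nu_{\theta(t)}$. For each simple zero, the starts whose trajectories converge to it form a set of measure exactly $1/\D$.
\end{theorem}

\begin{proof}
Choose $t_0$ with $\theta(t_0)>\max r$. By \eqref{eq:s}, every trajectory exists up to time $t_0$. Let $\Omega_t$ be the open set of starts whose trajectories exist through time $t$. The flow maps $\Omega_t$ diffeomorphically onto a subset of $U_{\theta(t)}$. We have $\rho=1$ at $s=0$. So, by \eqref{eq:transport} and Liouville's formula, the flow carries $m|_{\Omega_t}$ to the restriction of $\nu_{\theta(t)}$ to that subset. For $t_1>t_0$, Tonelli's theorem and \eqref{eq:rate} now give
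\[
\int_{t_0}^{t_1}\!\!\int_{\Omega_t}|\dot\ell(x(t),t)|\,dm\,dt\le\int_{t_0}^{t_1}\!\!\int|\dot\ell|\,d\nu_{\theta(t)}\,dt<\infty .
\]
Therefore, for almost every start, $\ell$ stays bounded on the part of $[t_0,t_1]$ where the trajectory exists. The trajectory then remains in a compact subset of $\{\lambda>0\}$, so it continues through $t_1$. Thus $m(\Omega_t)=1$ for all $t$. The law of $x(t)$ is a probability measure dominated by $\nu_{\theta(t)}$, so the two are equal by Lemma \ref{lem:mass}. Also $\|f\|^2\le r<\theta$ along the flow.

Let $\zeta$ be a simple zero, and let $V$ be a neighborhood whose closure contains no other zero. Choose $t$ so large that $r>\theta(t)$ on $\partial V$. No trajectory meets $\partial V$ after time $t$. Those inside $V$ converge to $\zeta$, since $r\to0$, and those outside do not. Hence the basin has measure $\nu_{\theta(t)}(V)=1/\D$.
\end{proof}

In particular, if all zeros are simple, the flow from a uniform start converges to an exactly uniform zero. The condition numbers of the zeros play no role in this statement.

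\section{Methods}\label{sec:methods}

\subsection{The Algorithm}

Algorithm \ref{alg:LM} applies Euler's method to \eqref{eq:ode}. One iteration evaluates $f$ and $Df$ and solves one linear system, at a cost of $O(N+n^3)$ arithmetic operations (see \cite[Section 2.2]{BC}).

\begin{algorithm}
\caption{Levenberg--Marquardt iteration}\label{alg:LM}
\begin{algorithmic}
\STATE \textbf{Input:} system $f$, unit vector $x^{(0)}$, tolerances $\eps,\delta\in(0,1]$, iteration count $K$
\STATE \textbf{Initialize:} $\theta_0=3nd/\delta$, \ $\Lambda=\log(\theta_0/\eps)$, \ $h=\Lambda/(2K)$
\FOR{$k=0,\dots,K-1$}
\STATE $x=x^{(k)}$, \ $J=Df(x)(I-xx^*)$, \ $\lambda=\theta_0e^{-2hk}-\sum_i d_i|f_i(x)|^2$
\STATE if $\lambda\le0$, stop and report failure
\STATE $y=x-h\,(J^*J+\lambda I)^{-1}J^*f(x)$
\STATE $x^{(k+1)}=y/\|y\|$
\ENDFOR
\STATE \textbf{Output:} $x^{(K)}$
\end{algorithmic}
\end{algorithm}

\subsection{A Single Step}

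The usual error bound for Euler's method grows exponentially with the Lipschitz constant of the vector field, so it cannot give a polynomial step size here. Errors in the law behave better. Applying the same map to two measures never increases their total variation distance, so these errors only add. The next lemma bounds the error of one step, away from the boundary of $U_\theta$.

\begin{lemma}[One step]\label{lem:step}
There is an absolute constant $c_1\in(0,1]$ with the following property. Let $\|f\|_\infty\le1$, let $\eta,\eps\in(0,1]$, and let $\theta(t)\ge\eps$. Put
\[
a=c_1\eta^{3/2}\eps^{1/2}d^{-2},\qquad S=\{x\in\PP^n:\lambda(x,t)\ge\eta\,\theta(t)\},
\]
and let $h=\alpha a$ with $0<\alpha\le1$. Let $T$ be the map from $U_{\theta(t)}$ to $\PP^n$ induced by $x\mapsto x+hv(x,t)$. Then $T$ is injective on $S$ and maps $S$ into $U_{\theta(t+h)}$. On $S$, its Jacobian with respect to $m$ is positive, and
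\begin{align}
\rho(Tx,t+h)\,\Jac T(x)&\ge(1-Cn\alpha^2)\,\rho(x,t),\label{eq:step1}\\
|\ell(Tx,t+h)-\ell(x,t)|&\le\min\big\{\alpha,\ h|\dot\ell(x,t)|+2\alpha^2\big\}.\label{eq:step2}
\end{align}
\end{lemma}

The proof is in Appendix \ref{app:step}.

\subsection{Complexity on Every System}

\begin{theorem}[Law of the output]\label{thm:discrete}
There is an absolute constant $C_2$ with the following property. Let $f$ be any system with $\|f\|_\infty\le1$. Run Algorithm \ref{alg:LM} with $x^{(0)}$ uniform and
\begin{equation}\label{eq:K}
K\ge C_2\,\frac{n^7d^{11/2}\Lambda^5}{\delta^4\eps},\qquad \Lambda=\log\frac{3nd}{\delta\eps}.
\end{equation}
Then, for every Borel set $X\subset\PP^n$,
\[
\big|\Pr(\text{the algorithm outputs a point of }X)-\nu_\eps(X)\big|\le\delta .
\]
In particular, with probability at least $1-\delta$ it outputs a point with $\|f(x)\|^2<\eps$.
\end{theorem}

The proof discards the mass that comes within a relative distance $\eta$ of the boundary $\lambda=0$. The main point is that the total amount discarded is $O(\sqrt d\,n^2\eta\Lambda)$, whatever the system and however many steps are taken. See Appendix \ref{app:discrete}.

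\subsection{Switching to Newton's Method}

For a simple zero $\zeta$, let $\kappa(f,\zeta)=\|(Df(\zeta)|_{\zeta^\perp})^{-1}\|$.

\begin{lemma}[Neighborhood of a zero]\label{lem:local}
There is an absolute constant $c_3>0$ with the following property. Let $\|f\|_\infty\le1$, and let $\zeta$ be a simple zero. Then $\zeta$ has an open neighborhood $V_\zeta$ that consists of approximate zeros associated with $\zeta$, whose closure contains no other zero, and on whose boundary $r>c_3(d\,\kappa(f,\zeta))^{-4}$.
\end{lemma}

The proof is in Appendix \ref{app:local}.

\begin{corollary}\label{cor:uniform}
In Theorem \ref{thm:discrete}, suppose that $\eps\le c_3(d\kappa)^{-4}$. Let $Z$ be any set of simple zeros with $\kappa(f,\zeta)\le\kappa$. Then, with probability at least $|Z|/\D-\delta$, the output is an approximate zero associated with a member of $Z$.
\end{corollary}

\begin{proof}
The sets $V_\zeta$ are disjoint, because a Newton sequence has at most one limit. By Lemma \ref{lem:mass}, each has $\nu_\eps$-measure $1/\D$ for $\zeta\in Z$. Apply Theorem \ref{thm:discrete} to their union.
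\end{proof}

So the cost is governed by the conditioning of a typical zero, not of the worst one. If all $\D$ zeros satisfy $\kappa(f,\zeta)\le\kappa$, the zero found is uniform up to an error $\delta$ in total variation.

\subsection{Random Systems}

We use one probabilistic estimate, due to B\"urgisser and Cucker \cite[Theorem 3.6]{BC}. Let $d\ge2$, and let $f=\bar f+g$, where $\bar f$ is any fixed system and $g$ is Gaussian. Then $f$ almost surely has $\D$ simple zeros, and
\begin{equation}\label{eq:BC}
\mathbb E\Big[\frac1\D\sum_{f(\zeta)=0}\big\|(Df(\zeta)|_{\zeta^\perp})^{-1}\Delta^{1/2}\big\|^2\Big]\le\frac{e(n+1)}2 .
\end{equation}

\begin{theorem}[Polynomial complexity]\label{thm:gauss}
There are absolute constants $C_4$ and $c_4$ with the following property. Let $d\ge2$ and $0<\delta\le1/2$. Let $f=\bar f+g$, where $\|\bar f\|_\infty\le R$ and $g$ is Gaussian. Put
\[
M=R+C_4\sqrt{n\log(2d/\delta)},\qquad \eps=\frac{c_4\,\delta^2}{n^2d^4M^4}.
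\]
Run Algorithm \ref{alg:LM} on $f/M$, with tolerances $\eps$ and $\delta/3$, and with the least $K$ that \eqref{eq:K} allows for these tolerances.
\begin{enumerate}
\item If $x^{(0)}$ is uniform and independent of $g$, then the output is an approximate zero of $f$ with probability at least $1-\delta$, and
\[
K=O\big(n^9d^{19/2}M^4\delta^{-6}\log^5(ndM/\delta)\big).
\]
\item If $R=0$, so that $f$ is Gaussian, the same holds for every fixed $x^{(0)}$, and
\[
K=O\big(n^{11}d^{19/2}\delta^{-6}\log^7(nd/\delta)\big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
First we bound $\|g\|_\infty$. By homogeneity, $\|g(y)\|\le e\|g\|_\infty$ for $\|y\|\le1+1/d$. Cauchy's estimate then shows that $g$ is $ed\|g\|_\infty$-Lipschitz on the unit ball. Take a net of the unit sphere with mesh $1/(2ed)$ and at most $(1+4ed)^{2n+2}$ points. The norm $\|g\|_\infty$ is at most twice the maximum of $\|g(x)\|$ over the net. At each point of the net, $\mathbb E\exp(\|g(x)\|^2/4)=2^n$. A union bound shows that, for $C_4$ large, $\|f\|_\infty\le M$ except with probability $\delta/3$.

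Next, let $Z$ be the set of zeros with $\kappa(f,\zeta)^2\le3e(n+1)/(2\delta)$. Since $\Delta\succeq I$, \eqref{eq:BC} and Markov's inequality give $\mathbb E|Z|/\D\ge1-\delta/3$. Dividing $f$ by $M$ multiplies $\kappa$ by $M$ and does not change the Newton map. So, for $c_4$ small, Corollary \ref{cor:uniform} applies to $f/M$ and $Z$ whenever $\|f\|_\infty\le M$. The probability of success is therefore at least
\[
\mathbb E|Z|/\D-\delta/3-\Pr(\|f\|_\infty>M)\ge1-\delta .
\]
The bounds on $K$ follow by substituting $\eps$ and $M$ in \eqref{eq:K}.

Finally, let $R=0$. For unitary $Q$, running the algorithm on $f\circ Q^{-1}$ from $Qx^{(0)}$ produces the iterates $Qx^{(k)}$. The law of $f$ is unitarily invariant, and the parameters do not depend on $f$. Hence the probability of success is the same for all $x^{(0)}$, and equals its average over a uniform start.
\end{proof}

Taking $R=1/\sigma$ in part 1 and rescaling gives a smoothed bound. For Gaussian noise of size $\sigma$ added to any system with $\|\bar f\|_\infty\le1$, the number of iterations is polynomial in $n$, $d$, $1/\sigma$ and $1/\delta$.

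\section{Demonstration}\label{sec:demo}

The two examples below can be computed by hand. They illustrate the transport law and check its constants.

\subsection{Coordinate Functions}

Let $f_i(x)=x_i$ for $i=1,\dots,n$. Then $r=1-|x_0|^2$ and $A=I-ff^*$. Equation \eqref{eq:rdot} becomes
\[
\dot r=-\frac{2r(1-r)}{1+\theta-2r},
\]
which has the first integral $r(1+\theta-r)/\theta$. Letting $\theta\to\infty$ shows that this integral equals the starting value $r_*$ of $r$. Rearranging gives $\lambda(1-r)=(1-r_*)\theta$. So the damping stays positive, and the trajectory converges to the zero $(1,0,\dots,0)$, unless it starts on the hyperplane $x_0=0$.

Under $m$, the variable $r$ has density $nr^{n-1}$ on $[0,1]$. For $b\le\min\{\theta,1\}$,
\[
\nu_\theta(r<b)=\theta^{-n}\int_0^b(1+\theta-r)^{n-1}(1+\theta-2r)\,nr^{n-1}\,dr=\Big(\frac{b(1+\theta-b)}{\theta}\Big)^n .
\]
This is the uniform measure of the starts that lie in $\{r<b\}$ at level $\theta$, as Theorem \ref{thm:basins} requires.

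\subsection{A Quadratic Equation}

Let $n=1$ and $f=x_0x_1$. The variable $q=|x_1|^2$ is uniform on $[0,1]$ under $m$, and
\[
r=2q(1-q),\qquad A=(1-2q)^2 .
\]
For $\theta<1/2$, the set $U_\theta$ has two components. One of them is $\{q<b\}$, where $b<1/2$ solves $2b(1-b)=\theta$. Its mass is
\[
\frac1\theta\int_0^b\big((1-2q)^2+\theta-2q(1-q)\big)\,dq=\frac{\theta b+b(1-b)(1-2b)}{\theta}=\frac12 .
\]
The value is exact at every such level, not only in the limit $\theta\to0$, in agreement with Lemma \ref{lem:mass}.

\section{Discussion}\label{sec:discussion}

The results leave several questions open.

First, we have not optimized the exponents. Lemma \ref{lem:step} uses the worst behavior on $S$ at every step, although most of the mass lies far from the boundary. An adaptive step, or an integrator of higher order, should need fewer iterations.

Next, Theorem \ref{thm:gauss}, like Smale's theorem, holds with high probability. The factor $\delta^{-6}$ is not integrable, so we do not obtain a bound on the average running time. Similarly, the bound of Theorem \ref{thm:discrete} is polynomial in $1/\eps$, not in $\log(1/\eps)$. The loss comes from following a narrow curved valley of the residual with straight steps.

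The exact transport law also depends on the damping rule and on the complex structure. We prove nothing about trust-region rules, full steps, or real systems.

Finally, the regularization is essential to our argument. It lets the trajectories begin in the uniform distribution and divides them evenly among the zeros. We know of no such law for the unregularized path of \cite{Smale81,AS}, and our method does not bound the complexity of that path.

\appendix

\section{Proof of Lemma \ref{lem:step}}\label{app:step}

Extend $\lambda$, $\ell$ and $\rho$ to nonzero vectors $x$ by evaluating them at $x/\|x\|$. Extend $v$ by $v(x,t)=\|x\|\,v(x/\|x\|,t)$. Then $v(\omega x,t)=\omega v(x,t)$ for every nonzero $\omega\in\C$. We regard these as functions of the $2n+3$ real variables $(\re x,\im x,t)$, and estimate their derivatives by making those variables complex.

\begin{lemma}\label{lem:analytic}
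There is an absolute constant $c_0\in(0,1]$ with the following property. Under the hypotheses of Lemma \ref{lem:step}, let $x\in S$ be a unit vector, and put $b=c_0\eta\sqrt\eps/d^2$. Then $\ell$, $\log\rho$, $\re v$ and $\im v$ extend holomorphically to a neighborhood of the closed complex ball of radius $b$ about $(x,t)$. On that ball, $\ell$ differs from its central value by at most $1$, $\log\rho$ differs from its central value by at most $n$, and the extensions of $\re v$ and $\im v$ have norm at most $C/\sqrt\eta$.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $c_0$. Symbols without a tilde denote values at the center, and $F=f(x)$. A complex value of the variables gives a column vector $y$ that continues $x$, a row vector $y^\#$ that continues $x^*$, and a time $\tilde t$. Put
\[
\tau=(y^\#y)^{1/2},\qquad \tilde F=\diag(\tau^{-d_i})f(y),\qquad
\tilde J=\diag(\tau^{1-d_i})Df(y)-\tau^{-1}\Delta\tilde F\,y^\# .
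\]
At real points these are $f$ and $J$ evaluated at $y/\|y\|$. Let $\tilde F^\#$ and $\tilde J^\#$ be the holomorphic continuations of their adjoints.

We have $\|f(y)\|\le\max\{1,\|y\|\}^d$. On a complex ball of radius $c/d$, the powers $\tau^{\pm d_i}$ are bounded by $C$, and Cauchy's estimate gives $\|Df(y)\|\le Cd$. Hence $\|\tilde F\|\le C$ and $\|\tilde J\|\le Cd$ on that ball. Recall that $\eps\le\theta$ and $\eta\theta\le\lambda$. On the ball of radius $b$, the Schwarz lemma gives
\begin{equation}\label{eq:FJ}
\|\tilde F-F\|\le Cdb\le Cc_0\,\eta\sqrt\theta/d,\qquad
\|\tilde J-J\|\le Cd^2b\le Cc_0\sqrt\lambda .
\end{equation}
The same bounds hold for $\tilde F^\#-F^*$ and $\tilde J^\#-J^*$.

Since $\|\Delta F\|\le\sqrt{d\theta}$, the function $\tilde r=\tilde F^\#\Delta\tilde F$ satisfies $|\tilde r-r|\le Cc_0\eta\theta$. Since $|\tilde t-t|\le b\le c_0\eta$, we also have $|\tilde\theta-\theta|\le Cc_0\eta\theta$. Therefore
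\begin{equation}\label{eq:lam}
|\tilde\lambda-\lambda|\le Cc_0\lambda .
\end{equation}

Let $H=(A+\lambda I)^{-1/2}$, so that $\|HJ\|\le1$ and $\|H\|\le\lambda^{-1/2}$. By \eqref{eq:FJ} and \eqref{eq:lam},
\[
H(\tilde J\tilde J^\#+\tilde\lambda I)H=I+L,\qquad \|L\|\le Cc_0 .
\]
For $c_0$ small, the required extensions are given by
\begin{align*}
\tilde\ell-\ell&=\log(\tilde\lambda/\lambda)+2(\tilde t-t),\\
\log\tilde\rho-\log\rho&=\tr\log(I+L)+2n(\tilde t-t),\\
\tilde v&=-\tau\,(\tilde J^\#H)(I+L)^{-1}(H\tilde F).
\end{align*}
The first two expressions are bounded by $1$ and $n$. In the third, $\|\tilde J^\#H\|\le2$ and $\|H\tilde F\|\le2\sqrt{\theta/\lambda}\le2/\sqrt\eta$. The conjugate $\bar v$ extends by reflection, with the same bound, and so do $\re v$ and $\im v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Fix a unit vector $x\in S$ and write $v=v(x,t)$. Let $Dv$ be the real derivative of the vector field with respect to $x$. By Lemma \ref{lem:analytic} and Cauchy's estimate, $\|Dv\|\le C/(b\sqrt\eta)$ on the real ball of radius $b/2$ about $x$. Since $a=(c_1/c_0)\,b\sqrt\eta$, we may choose $c_1$ so that
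\begin{equation}\label{eq:a}
a(1+\|v\|)\le b/10,\qquad a\|Dv\|\le1/2\ \text{ on that ball}.
\end{equation}
In particular, \eqref{eq:lam} shows that $\lambda(Tx,t+h)>0$.

\emph{Injectivity.} Write $T$ also for the map $y\mapsto y+hv(y,t)$ on vectors. Suppose that $x'\in S$ is a unit vector with $Tx=\omega Tx'$. Both $\|Tx\|$ and $\|Tx'\|$ lie in $[1,2]$, so $|\omega|\le2$. Then
\[
\|\omega x'-x\|\le|\omega|\,\|x'-Tx'\|+\|Tx-x\|<b/2 .
\]
By \eqref{eq:a}, $T$ is injective on the ball of radius $b/2$ about $x$. Since $T(\omega x')=Tx$, we get $\omega x'=x$.

\emph{The Jacobian.} For real $|s|\le a$, let $T_s(y)=y+sv(y,t)$. Its derivative at $x$ maps $\omega x$ to $\omega T_sx$, so it scales area on the line $\C x$ by $\|T_sx\|^2$. At $T_sx$, lengths in $\PP^n$ are Euclidean lengths transverse to $\C T_sx$, divided by $\|T_sx\|$. As $v\perp x$, the induced map of $\PP^n$ has Jacobian
\[
\Jac T_s(x)=\det(I+sDv)\,(1+s^2\|v\|^2)^{-(n+1)}>0 .
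\]
Consider
\[
\Psi(s)=\log\rho(x+sv,t+s)-\log\rho(x,t)+\log\det(I+sDv)-(n+1)\log(1+s^2\|v\|^2).
\]
By Lemma \ref{lem:analytic} and \eqref{eq:a}, $\Psi$ extends holomorphically to the disc $|s|\le a$, where $|\Psi|\le Cn$. Clearly $\Psi(0)=0$. The derivative of $\log\Jac T_s$ at $s=0$ is $\dv v$, so
\[
\Psi'(0)=\partial_t\log\rho+v\cdot\nabla\log\rho+\dv v=0
\]
by Lemma \ref{lem:transport}. The Schwarz lemma gives $|\Psi(h)|\le Cn\alpha^2$, which implies \eqref{eq:step1}.

\emph{The damping.} The function $\Phi(s)=\ell(x+sv,t+s)-\ell(x,t)$ extends to the same disc, with $|\Phi|\le1$, $\Phi(0)=0$ and $\Phi'(0)=\dot\ell$. The Schwarz lemma gives $|\Phi(h)|\le\alpha$ and $a|\dot\ell|\le1$. Applied to $\Phi(s)-s\dot\ell$, it gives $|\Phi(h)-h\dot\ell|\le2\alpha^2$. This proves \eqref{eq:step2}.
\end{proof}

\section{Proof of Theorem \ref{thm:discrete}}\label{app:discrete}

We first bound the integral of the right side of \eqref{eq:rate} over a boundary layer. Define
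\[
Y(\theta)=\int_{U_\theta}p_x'(\theta-r(x))\,dm .
\]

\begin{lemma}\label{lem:layer}
For $0<\theta'<\theta$,
\[
0\le Y(\theta)\le n\theta^{n-1},\qquad
\int_{\{\theta'\le r<\theta\}}p_x'(\theta-r)\,dm\le Y(\theta)-Y(\theta').
\]
\end{lemma}

\begin{proof}
The polynomial $p_x$ has nonnegative coefficients. So $p_x$ is convex and $p_x'$ is nonnegative and nondecreasing on $[0,\infty)$. For $s>0$, Lemma \ref{lem:mass} gives
\[
(\theta+s)^n=\int_{U_{\theta+s}}p_x(\theta+s-r)\,dm\ge\int_{U_\theta}\big(p_x(\theta-r)+s\,p_x'(\theta-r)\big)\,dm=\theta^n+sY(\theta).
\]
Letting $s\to0$ proves the first claim. For the second, note that the part of $Y(\theta)$ coming from $U_{\theta'}$ is at least $Y(\theta')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
For all $k\ge0$, let $\theta_k=\theta_0e^{-2hk}$, and let $t_k$ be the corresponding time. Then $\theta_K=\eps$, $hK=\Lambda/2$ and $\Lambda\ge1$. Set
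\[
\eta=\frac{\delta}{36\sqrt d\,n^2\Lambda}.
\]
Let $a$ be as in Lemma \ref{lem:step}, and let $\alpha=h/a$. Then
\begin{equation}\label{eq:alpha}
Kn\alpha^2=\frac{n\Lambda^2d^4}{4c_1^2K\eta^3\eps}\le C\,\frac{n^7d^{11/2}\Lambda^5}{K\delta^3\eps}\le\frac{C\delta}{C_2}.
\end{equation}
For $C_2$ large, we therefore have $\alpha\le1/20$ and $h\le a\le\eta$. Write $\rho_k$, $\ell_k$, $S_k$ and $T_k$ for the objects of Lemma \ref{lem:step} at time $t_k$.

\emph{A common lower bound.} On $U_{\theta_k}$ put
\[
\chi_k=\min\{1,(\ell_k-\log\eta)_+\},\qquad w_k=\chi_k\rho_k,
\]
and let both vanish elsewhere. Then $w_k$ is supported in $S_k$, and $w_km\le\nu_{\theta_k}$. Let $P_k$ be the law of $x^{(k)}$, with the failed runs removed. Define measures
\[
Q_0=\min\{1,w_0\}\,m,\qquad Q_{k+1}=\big((T_k)_*Q_k\big)\wedge(w_{k+1}m),
\]
where $\wedge$ denotes the minimum of two measures. The algorithm does not fail at points of $S_k$. By induction, $Q_k\le P_k$ and $Q_k\le w_km$. In particular, $Q_K$ lies below both $P_K$ and $\nu_\eps$, and each of these has mass at most one. So it suffices to show that $Q_K$ has mass at least $1-\delta$.

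Since $r\le d$, at time $t_0$ we have $\lambda/\theta_0\ge1-\delta/(3n)$ everywhere. Hence $\chi_0=1$ and $\rho_0\ge(\lambda/\theta_0)^n\ge1-\delta/3$. Thus $Q_0$ has mass at least $1-\delta/3$.

\emph{The loss in one step.} Let $e_k$ be the mass of $Q_k$ minus the mass of $Q_{k+1}$. It is the mass of $((T_k)_*Q_k-w_{k+1}m)_+$, and this only grows if $Q_k$ is replaced by $w_km$. The map $T_k$ is injective on $S_k$, so a change of variables and \eqref{eq:step1} give
\[
e_k\le\int_{S_k}\big(w_k-(w_{k+1}\circ T_k)\Jac T_k\big)_+dm
\le Cn\alpha^2+\int_{S_k}(\chi_k-\chi_{k+1}\circ T_k)_+\,\rho_k\,dm .
\]
Where $\lambda\ge3\eta\theta_k$, \eqref{eq:step2} gives $\ell_{k+1}\circ T_k\ge\log\eta+\log3-1/20>\log\eta+1$, so the last integrand vanishes. Elsewhere, $(\chi_k-\chi_{k+1}\circ T_k)_+\le h|\dot\ell|+2\alpha^2$. By \eqref{eq:rate},
\begin{equation}\label{eq:ek}
e_k\le Cn\alpha^2+2\sqrt d\,h\,I_k,\qquad I_k=\theta_k^{1-n}\int_{\{0<\lambda<3\eta\theta_k\}}p_x'(\lambda)\,dm .
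\end{equation}

\emph{The total loss.} Let $q=\lceil2\eta/h\rceil$, so that $2\eta\le hq\le3\eta$. Since $\eta\le1/8$,
\[
\theta_{k+q}\le e^{-4\eta}\theta_k\le(1-3\eta)\theta_k .
\]
The domain of integration in $I_k$ therefore lies in $\{\theta_{k+q}\le r<\theta_k\}$. Put $y_k=\theta_k^{1-n}Y(\theta_k)$. Lemma \ref{lem:layer} gives $0\le y_k\le n$ and
\[
I_k\le y_k-e^{-2(n-1)hq}\,y_{k+q}\le y_k-y_{k+q}+6n^2\eta .
\]
The differences telescope, so
\[
h\sum_{k<K}I_k\le hqn+6n^2\eta\,hK\le3n\eta+3n^2\eta\Lambda\le6n^2\eta\Lambda .
\]
By the choice of $\eta$, the second terms in \eqref{eq:ek} sum to at most $12\sqrt d\,n^2\eta\Lambda=\delta/3$. By \eqref{eq:alpha}, the first terms sum to at most $\delta/3$ when $C_2$ is large. Hence $Q_K$ has mass at least $1-\delta$.

The last assertion of the theorem follows by taking $X=U_\eps$.
\end{proof}

\section{Proof of Lemma \ref{lem:local}}\label{app:local}

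We use the projective $\gamma$-theorem \cite[Chapter 14, Theorem 1]{BCSS} in the following form. There is an absolute constant $u_0\in(0,1/4]$ with this property. Let $\zeta$ be a simple zero of unit norm, and let $\gamma\ge1$ satisfy
\begin{equation}\label{eq:gamma}
\big\|(Df(\zeta)|_{\zeta^\perp})^{-1}D^kf(\zeta)/k!\big\|\le\gamma^{k-1}\qquad\text{for all }k\ge2 .
\end{equation}
If $z\perp\zeta$ and $\|z\|\le u_0/\gamma$, then $\zeta+z$ is an approximate zero associated with $\zeta$.

\begin{proof}
Write $\kappa=\kappa(f,\zeta)$. For unit vectors $w_1,\dots,w_k$, apply Cauchy's estimate to $f(\zeta+\sum_js_jw_j)$ on the polydisc $|s_j|\le1/(kd)$, where $\|f\|\le e$. This gives
\[
\|D^kf(\zeta)\|\le e(kd)^k\le k!\,e(ed)^k .
\]
For $k=1$ it shows that $\kappa\ge1/(ed)$. It follows that \eqref{eq:gamma} holds with $\gamma=e^3d^2\kappa$, and that $\gamma\ge e^2d$.

Let $V_\zeta$ be the set of points $\zeta+z$ with $z\perp\zeta$ and $\|z\|<u_0/\gamma$. These are approximate zeros associated with $\zeta$. For $\|z\|\le u_0/\gamma$, Taylor's formula gives
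\[
\kappa\,\|f(\zeta+z)\|\ge\|z\|-\sum_{k\ge2}\gamma^{k-1}\|z\|^k\ge\tfrac23\|z\| .
\]
Normalizing $\zeta+z$ divides each component of $f$ by at most $(1+\|z\|^2)^{d/2}\le4/3$. Hence $r\ge\|z\|^2/(4\kappa^2)$ on the closure of $V_\zeta$. So $\zeta$ is the only zero there, and on the boundary
\[
r\ge\frac{u_0^2}{4e^6}\,(d\kappa)^{-4}.
\]
Any $c_3<u_0^2/(4e^6)$ has the required property.
\end{proof}

\end{document}
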